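\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dec}{\operatorname{dec}}

\title{On the round complexity of distributed splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak splitting is the problem of coloring variables red and blue so that every constraint contains both colors. Let $\delta$ be the smallest size of a constraint and let $r$ be the largest number of constraints containing a variable. The problem is complete for polylogarithmic derandomization in the LOCAL model of distributed computing.

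We determine its deterministic round complexity, up to a constant factor, whenever $\delta\ge \log^{c}(r\log n)$ for an absolute constant $c$. Our bounds are as follows.
\begin{itemize}
\item Deterministically, $O(\log n/\log\delta)$ rounds suffice. This matches the lower bound of [Bamberger, Ghaffari, Kuhn, Maus, Uitto; PODC 2019] and is constant for $\delta=n^{\Omega(1)}$. For unrestricted $r$, the previous upper bound was $\tilde O(\log^2 n)$ [Ghaffari, Grunau; FOCS 2024].
\item With randomness, $O(1+\log\log n/\log\delta)$ rounds suffice if also $r\le\delta^{O(1)}$. This too is optimal.
\item A coloring that splits every constraint in proportion $1/2\pm\epsilon$ can be found deterministically with an extra factor of $\log^{(j)}n$, for any fixed $\epsilon$ and $j$.
\end{itemize}
The main tool is a procedure that compresses the list of candidate values of each variable to logarithmic length while keeping the assignment nearly uniform with respect to every test with a short description.
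\end{abstract}

\maketitle

\section{Introduction}
Let $V$ be a set of variables and let $\mathcal C$ be a collection of subsets of $V$, called constraints. Write
\[
\delta=\min_{C\in\mathcal C}|C|,\qquad r=\max_{v\in V}\#\{C\in\mathcal C: v\in C\}.
\]
The parameter $r$ is the \emph{rank}. A \emph{weak splitting} is a red/blue coloring of $V$ under which no constraint is monochromatic. By the Lov\'asz Local Lemma (LLL), one exists as soon as
\begin{equation}\label{eq:lll}
e\cdot r\delta\cdot 2^{1-\delta}\le 1 .
\end{equation}
We consider this problem in the LOCAL model \cite{Lin}. The network is the incidence graph of $V$ and $\mathcal C$, and its nodes have distinct identifiers in $[n]$, where $n$ is a known polynomial upper bound on its size. In each round, every node exchanges arbitrary messages with its neighbors. Local computation is free.

When $\delta\ge 3\log n$, a uniformly random coloring succeeds with high probability and needs no communication. Doing without randomness is much harder. Ghaffari, Kuhn, and Maus \cite{GKM} introduced weak splitting, and their work together with that of Ghaffari, Harris, and Kuhn \cite{GHK} shows that it is complete in the following sense. A deterministic polylogarithmic algorithm for weak splitting with polylogarithmic $\delta$ derandomizes every polylogarithmic algorithm for a locally checkable problem.

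Bamberger, Ghaffari, Kuhn, Maus, and Uitto \cite{BGKMU} gave a deterministic algorithm which, for $\delta\ge2\log n$, takes $O((r/\delta)\log^2n)+\tilde O(\log^3n)$ rounds. They also proved lower bounds \cite[Theorem 2.10, Corollary 2.11]{BGKMU} of
\begin{equation}\label{eq:lower}
\Omega\Big(\frac{\log n}{\log\delta}\Big)\ \text{ deterministic rounds}\qquad\text{and}\qquad \Omega\Big(\frac{\log\log n}{\log\delta}\Big)\ \text{ randomized rounds},
\end{equation}
valid already for $r=2$. These come from sinkless orientation of regular graphs \cite{BFH,CKP}, and all constraints in the hard instances have size $\Theta(\delta)$.

The dependence on the rank was removed by the network decomposition of Rozho\v{n} and Ghaffari \cite{RG}. The faster decomposition of Ghaffari and Grunau \cite{GG} gives $\tilde O(\log^2 n)$ rounds, which is essentially the limit of the standard use of network decomposition. On the randomized side, $\operatorname{poly}(\log\log n)$ rounds were obtained for vertex splitting by Halld\'orsson, Maus, and Nolin \cite{HMN}, and recently for the LLL with a polynomial criterion by Flin, Ghaffari, Halld\'orsson, Maus, and Nolin \cite{FGHMN}.

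More is known when the rank is small. The case $r=2$ is the degree splitting problem \cite{GS,GHKMSU,MNS}. When $r\le\delta^{1-\Omega(1)}$, the local version of Hall's theorem due to Brandt, Maus, Narayanan, Schager, and Uitto \cite{BMNSU} gives each constraint two private variables in $O(\log n/\log\delta)$ rounds. This approach needs more variables than constraints. It therefore misses the basic case in which the constraints are the neighborhoods of a graph. We know of no earlier sublogarithmic deterministic bound for polylogarithmic or larger $\delta$ and unrestricted rank.

\subsection{Our results}
We show that the first bound in \eqref{eq:lower} is tight.

\begin{theorem}\label{thm:weak}
There is an absolute constant $c$ such that, if $\delta\ge\log^{c}(r\log n)$, then a weak splitting can be computed deterministically in $O(\log n/\log\delta)$ rounds.
\end{theorem}

\begin{remark}
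The hypothesis holds for every rank once $\delta\ge\operatorname{polylog}n$, and for the neighborhoods of a $\Delta$-regular graph once $\Delta\ge\operatorname{poly}(\log\log n)$. Apart from the term $\log\log n$, it is polynomially related to \eqref{eq:lll}. It excludes constant $\delta$, so the theorem does not address the conjecture of Chang and Pettie \cite{CP} on the LLL in bounded-degree graphs.
\end{remark}

Theorem~\ref{thm:weak} is a special case of a statement about CNF formulas. We write $\log^{(j)}$ for the $j$-fold iterated logarithm.

\begin{definition}
We call $(V,\mathcal C)$ a \emph{$(k,D)$-system} if every constraint has between $k$ and $D$ variables and meets at most $D$ constraints, itself included.
\end{definition}

\begin{theorem}\label{thm:cnf}
For every $j\ge1$ there is a constant $c$ with the following property. Suppose that the clauses of a CNF formula form a $(k,D)$-system with
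\begin{equation}\label{eq:cond}
k\ge\log^{c}(D\log n).
\end{equation}
Then in $O(\log n/\log k)$ rounds one can deterministically find an assignment under which every clause $C$ has $\Omega(|C|/\log^{(j)}n)$ true literals and $\Omega(|C|/\log^{(j)}n)$ false literals.
\end{theorem}

The method also handles balanced and multicolor splitting.

\begin{theorem}\label{thm:balanced}
For every $j\ge1$ and $\epsilon>0$ there is a constant $c$ such that the following can be done deterministically in any $(k,D)$-system satisfying \eqref{eq:cond}.
\begin{enumerate}[(T1)]
\item Given coefficients $a_{C,v}\in[-1,1]$, find in $O(\log^{(j)}n\cdot\log n/\log k)$ rounds a vector $\chi\in\{\pm1\}^V$ with $|\sum_{v\in C}a_{C,v}\chi_v|\le\epsilon|C|$ for every $C$.
\item Given $q\le D$, find in $O(\log n/\log k)$ rounds a $q$-coloring of $V$ in which every $C$ has at most $O(\log^{(j)}n)\cdot|C|/q+k^{2/3}$ variables of each color.
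\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{eq:lower}, the running time in (T1) is optimal up to the factor $\log^{(j)}n$.
\end{remark}

\subsection{Randomized algorithms}
Combining Theorem~\ref{thm:weak} with the shattering step of \cite{BGKMU} gives the following.

\begin{corollary}\label{cor:rand}
There is an absolute constant $c$ such that, if $\delta\ge\log^{c}(r\log\log n)$, then a weak splitting can be computed with probability at least $1-1/n$ in $O(1+\log(r\log n)/\log\delta)$ rounds.
\end{corollary}

For $r\le\delta^{O(1)}$, this matches the second bound in \eqref{eq:lower}.

\subsection{Techniques}
In $O(\log n/\log k)$ rounds, the network can be fractionally covered by regions of small radius so that each constraint meets regions of total weight $O(\sqrt k)$. Each region can split its share of every constraint by brute force. As in the work of Kuhn, Moscibroda, and Wattenhofer \cite{KMW} on linear programs, averaging these solutions preserves linear inequalities. The obstacle is cancellation: the average may well be zero.

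To prevent this, we ask all regions to correlate positively with a common vector $g$ on every constraint. This is a linear requirement, so it survives averaging. Optimizing a random linear function over a discrepancy polytope is an idea of Eldan and Singh \cite{ES}, but here $g$ has to be found deterministically. By duality, it is enough that few coordinates of $g$ can be predicted, to precision about $1/K$, by any rule with a short description. The resulting correlation is of order $1/K$.

A guarantee of this kind with $K=n^{O(1)}$ follows from the universal tables of Brandt, Latypov, and Schneider \cite{BLS}. Each identifier has a fixed list of candidates, and each region vetoes a few of them. Such a $K$ is far too large, since the correlation would be lost in the errors from averaging. Our main step (Proposition~\ref{prop:compress}) replaces $K$ by $O(\log K)$, in the spirit of Linial's color reduction \cite{Lin}. Each variable first selects a list of $O(\log K)$ values, with loss $K$. Each region then removes a small fraction of every list so that \emph{any} choice from what remains has loss $O(\log K)$.

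That such a removal exists is shown by duality and sampling, as in proofs of the dense model theorem \cite{Gow,RTTV}. Direct sampling would cost factors of $\log n$ and restrict us to $k\ge\operatorname{polylog}n$. We avoid this by encoding the samples so that each constraint takes part in only $O(\log(D\log n))$ scales (Lemma~\ref{lem:sample}).

\subsection{Organization}
Section~\ref{sec:prelim} constructs the regions. Section~\ref{sec:uniform} defines nearly uniform assignments and derives their existence from Proposition~\ref{prop:compress}. Section~\ref{sec:main} contains the algorithm and deduces all the results stated above. Proposition~\ref{prop:compress} is proved in Section~\ref{sec:compress}, and Lemma~\ref{lem:sample} in Section~\ref{sec:sample}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
Logarithms are to base $2$, and all nodes know the parameters. Implied constants may depend on $j$ and $\epsilon$. By enlarging $n$ and $c$, we may assume that $n$ is sufficiently large. We work with a $(k,D)$-system with $2\le k\le D\le n$, carrying coefficients $a_{C,v}\in[-1,1]\cap\frac1n\mathbb Z$ for $v\in C$. We set
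\[
\Lambda=\lceil\log(D\log n)\rceil .
\]
Sums over $m$ always run over $m\in\{1,2,4,\dots\}$. Summing geometric series gives, for $0\le x\le 1$,
\begin{equation}\label{eq:dyadic}
x\le\sum_m\frac8m\,\one[x\ge 8/m],\qquad\qquad \sum_m\frac1m\min\{1,(mx)^2\}\le4x .
\end{equation}
We use the minimax theorem in the following form. A finite system of linear inequalities has a solution in a compact convex set if every convex combination of the inequalities has one.

\subsection{Regions}
The next construction is a fractional version of the exponential clustering of Miller, Peng, and Xu \cite{MPX}.

\begin{lemma}\label{lem:regions}
In $O(\log n/\log k)$ rounds one can compute at most $n^2$ sets $R\subseteq V$, called \emph{regions}, with weights $w_R\ge0$, such that:
\begin{enumerate}[(R1)]
\item each region has a leader within distance $O(\log n/\log k)$ of all its members;
\item $\sum_{R\ni v}w_R=1$ for every $v\in V$;
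\item $\sum_{R:\,R\cap C\ne\emptyset}w_R\le2\sqrt k$ for every $C\in\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d$ be the distance in the network, $\lambda=k^{-1/8}$, and $\rho=\lceil8\log n/\log k\rceil$. Put $Z_v=\sum_{u\in V}\lambda^{d(u,v)}$, and let $Z'_v$ be the same sum restricted to $d(u,v)\le\rho$. Then $Z_v-Z_v'\le n\lambda^\rho\le1\le Z'_v$. Define
\[
p_u(v)=\lambda^{d(u,v)}\,\one[d(u,v)\le\rho]/Z_v' .
\]
The regions led by $u$ are the distinct nonempty sets $\{v:p_u(v)>t\}$ with $t\ge0$. The weight of a region is the length of the interval of $t$ that produces it. Then (R1) is clear, and (R2) says that $\sum_up_u(v)=1$.

Fix $v\in C$. Every $v'\in C$ has $d(v,v')\le2$, so
\[
p_u(v')\le2\lambda^{d(u,v')}/Z_{v'}\le2\lambda^{-4}\lambda^{d(u,v)}/Z_v .
\]
The sum in (R3) equals $\sum_u\max_{v'\in C}p_u(v')$, which is therefore at most $2\lambda^{-4}=2\sqrt k$.
\end{proof}

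These regions are fixed from now on. An \emph{exchange} consists of each leader collecting the data held by its region and sending a reply to each member. It takes $O(\log n/\log k)$ rounds.

\section{Nearly uniform assignments}\label{sec:uniform}
\subsection{Tests}
A \emph{labeling} $\phi$ attaches a nonempty binary string to some of the constraints. Its \emph{length} $|\phi|$ is the total length of these strings. We write $\phi_v$ for its restriction to the constraints containing $v$. For a subset $F$ of a finite alphabet, $\pi(F)$ denotes its density.

\begin{definition}
A \emph{test} on a finite alphabet $\Omega$ is a rule that gives a set $E_v(\phi)\subseteq\Omega$ for each variable $v$ and labeling $\phi$. The set may depend only on $\phi_v$, on the coefficients at $v$, and on the global parameters. It must be empty when $\phi_v$ is empty.
\end{definition}

Thus a labeling describes a guess $E_v(\phi)$ for the value of each variable. We want assignments for which such guesses are correct not much more often than by chance, up to an error proportional to the length of the description. Each region is allowed to disregard some of its variables.

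\begin{definition}\label{def:uniform}
An assignment $\omega\in\Omega^V$, together with numbers $s^R_v\in[0,1]$ for $v\in R$, is \emph{$(K,B,\theta)$-uniform} for the test $E$ if:
\begin{enumerate}[(U1)]
\item $\sum_{R\ni v}w_Rs^R_v\ge1-\theta$ for every $v$;
\item for every region $R$ and every labeling $\phi$,
\[
\sum_{v\in R}s^R_v\,\one[\omega_v\in E_v(\phi)]\le K\sum_{v\in R}\pi(E_v(\phi))+B|\phi| .
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:uniform}
Fix $j\ge1$. There are $1\le K=O(\log^{(j)}n)$ and $1\le B=O(\Lambda^{3j})$ such that, for every test on every finite alphabet, a $(K,B,1/4)$-uniform assignment can be computed in $j+1$ exchanges.
\end{proposition}

Note that $K$ and $B$ do not depend on the alphabet.

\subsection{Construction}
We begin with a polynomial loss. The proof is the table-and-veto argument of \cite{BLS}, applied to our tests.

\begin{lemma}\label{lem:base}
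For every test, an $(n^{11},5\Lambda/\log n,0)$-uniform assignment can be computed in one exchange.
\end{lemma}
\begin{proof}
Draw a table of independent uniform entries $\omega_{v,i}\in\Omega$, for $v\in[n]$ and $i\in[n^7]$. Fix an instance and a set $R\subseteq V$. A \emph{violation} consists of a nonempty set $S\subseteq R$, indices $(i_v)_{v\in S}$, and a labeling $\phi$, such that:
\begin{itemize}
\item every labeled constraint meets $S$, and $5\Lambda|\phi|\le|S|\log n$;
\item $\pi(E_v(\phi))\le n^{-10}$ and $\omega_{v,i_v}\in E_v(\phi)$ for every $v\in S$.
\end{itemize}
Given $S$ of size $t$, encode $\phi$ by visiting the variables of $S$ in order and listing the labeled constraints first met at each. A labeled constraint costs one continuation bit, at most $\Lambda$ bits for its index, and two bits per bit of its label. Each variable costs one stop bit. This is a prefix-free code of length at most $t+5\Lambda|\phi|\le t+t\log n$, so there are at most $(2n)^t$ choices of $\phi$. The expected number of violations is therefore at most
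\[
\sum_{t\ge1}(n\cdot n^7\cdot2n\cdot n^{-10})^t\le1/2 .
\]

Call violations \emph{disjoint} if they share no pair $(v,i_v)$. Disjoint violations depend on different entries, so the probability that there are $n^4$ pairwise disjoint ones is at most $2^{-n^4}$. There are at most $2^{n^3}$ choices of the instance and of $R$. Hence some table has fewer than $n^4$ pairwise disjoint violations for all of them. All nodes use the lexicographically first such table.

Each leader takes a maximal family of disjoint violations in its region and vetoes all their pairs $(v,i_v)$. A variable receives at most $n^2\cdot n^4<n^7$ vetoes, so it can take an entry that has not been vetoed. Set $s_v^R=1$.

Suppose that (U2) fails for $R$ and $\phi$, and let $S=\{v\in R:\omega_v\in E_v(\phi)\}$. Then $S\neq\emptyset$, $5\Lambda|\phi|\le|S|\log n$, and $\pi(E_v(\phi))\le|S|n^{-11}\le n^{-10}$ for $v\in S$. Erasing the labels of constraints that miss $S$ gives a violation with no vetoed pair, contrary to maximality.
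\end{proof}

The loss is then reduced by the following proposition, whose proof is postponed to Section~\ref{sec:compress}.

\begin{proposition}\label{prop:compress}
Fix $\gamma>0$ with $1/\gamma\in\mathbb N$, and let $2\le K\le n^{11}$. There is an integer $\ell=O_\gamma(\log K)$ with the following property. For every test $E$ on $\Omega$ there is a test $E'$ on $\Omega^\ell$ such that one exchange turns any $(K,B,\theta)$-uniform assignment for $E'$ into a $(900\ell,B',\theta+\gamma)$-uniform assignment for $E$, where $B'=O(\ell B\Lambda^2)+1$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Take $\gamma=1/(4j)$ and $K_0=n^{11}$. For $1\le i\le j$, let $\ell_i$ be the length given by Proposition~\ref{prop:compress} for $K_{i-1}$, and put $K_i=900\ell_i=O(\log^{(i)}n)$. Let $E^{(j)}$ be the given test, and let $E^{(i-1)}=(E^{(i)})'$, with lists of length $\ell_i$.

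Apply Lemma~\ref{lem:base} to $E^{(0)}$ and then apply Proposition~\ref{prop:compress} $j$ times. Since $\ell_1=O(\log n)$, the first application gives $B=O(\Lambda^3)$. For $i\ge2$ we have $\ell_i=O(\Lambda)$, so each later application multiplies $B$ by $O(\Lambda^3)$.
\end{proof}

\subsection{Encoding many labelings as one}
Duality will present us with a distribution on labelings, whereas (U2) concerns a single labeling. The next lemma bridges this gap. It is proved in Section~\ref{sec:sample}.

\begin{lemma}\label{lem:sample}
There is a rule, depending only on $n$ and $D$, by which each variable $v$ decodes from $\Phi_v$ a multiset $\dec_v(\Phi)$ of labelings of its constraints. This multiset is empty if $\Phi_v$ is empty, and the following holds.

Let $\mu$ be a finitely supported distribution on labelings with mean length $b$. For each $m\in\{1,2,4,\dots\}$, let $\phi^1,\dots,\phi^m$ be independent samples from $\mu$, and let $\mathcal M_v$ be the multiset of those $\phi^i_v$ that are nonempty. Then there are a nonrandom set $H_m\subseteq V$ and a random labeling $\Phi_m$, coupled with the samples, such that:
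\begin{enumerate}[(S1)]
\item $\dec_v(\Phi_m)$ is always either empty or equal to $\mathcal M_v$;
\item if $v\notin H_m$ and $m\cdot\mu(\phi_v\ne\emptyset)\ge1$, then $\dec_v(\Phi_m)=\mathcal M_v$ with probability at least $0.99$;
\item $\sum_m|H_m|/m\le b/\log^2n$ and $\sum_m\E|\Phi_m|/m=O(\Lambda^2b)$.
\end{enumerate}
\end{lemma}

\section{The splitting algorithm}\label{sec:main}
It is enough to prove our theorems for $j\ge3$. Take $K$ and $B$ from Proposition~\ref{prop:uniform}, and set
\[
Q=\lceil2000K\rceil,\qquad\xi=1/Q,\qquad T=\Lambda^4,\qquad\Omega=\{\xi,2\xi,\dots,1\}.
\]
Since $1/\xi=O(\log\log\log n)$ and $\Lambda\ge\log\log n$, we have $\xi^2\Lambda\to\infty$. In particular, $\xi\ge1/\Lambda$.

We use the following test on $\Omega$. An \emph{elementary} labeling $(C,\sigma)$ gives the single constraint $C$ a symbol $\sigma\in\{\circ,+,-\}$, written with two bits. For a labeling $\Phi$, let $\alpha_v$ be the number of members of $\dec_v(\Phi)$ of the form $(C,\circ)$. Let $\beta_v$ be the sum of $\pm a_{C,v}$ over the members of the form $(C,\pm)$. Define
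\[
E_v(\Phi)=\begin{cases}\{g\in\Omega:|\alpha_vg-\beta_v|\le4\xi\alpha_v\}&\text{if }\alpha_v\ge T/2,\\ \emptyset&\text{otherwise.}\end{cases}
\]
This set lies in an interval of length $8\xi$, so
\begin{equation}\label{eq:density}
\pi(E_v(\Phi))\le9\xi\cdot\one[\alpha_v\ge T/2].
\end{equation}

Let $B^*$ be a sufficiently large constant multiple of $TB\Lambda^2$. The algorithm has three steps.
\begin{enumerate}[(M1)]
\item Compute a $(K,B,1/4)$-uniform assignment $g\in\Omega^V$ for $E$, with numbers $s^R_v$.
\item The leader of each region $R$ finds $y^R\in[-1,1]^R$ such that, for every constraint $C$,
\begin{align}
\sum_{v\in C\cap R}g_vy^R_v&\ge\xi\sum_{v\in C\cap R}\big(s^R_v-\tfrac14\big)-B^*,\label{eq:corr}\\
\pm\sum_{v\in C\cap R}a_{C,v}y^R_v&\le|C\cap R|/\Lambda+B^*.\label{eq:disc}
\end{align}
\item Each variable outputs $y_v=\sum_{R\ni v}w_Ry^R_v$.
\end{enumerate}

\begin{theorem}\label{thm:vector}
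Suppose that \eqref{eq:cond} holds with $c=c(j)$ sufficiently large. Then the algorithm runs in $O(\log n/\log k)$ rounds, and its output $y\in[-1,1]^V$ satisfies, for every $C$,
\[
\Big|\sum_{v\in C}a_{C,v}y_v\Big|\le\frac{2|C|}{\Lambda}\qquad\text{and}\qquad\sum_{v\in C}|y_v|\ge\frac{\xi|C|}{4}.
\]
\end{theorem}

\subsection{Feasibility in a region}
\begin{lemma}\label{lem:feasible}
For every region $R$, the system \eqref{eq:corr}--\eqref{eq:disc} has a solution in $[-1,1]^R$.
\end{lemma}
\begin{proof}
Write $s_v=s_v^R$. All sums over $v$ below run over $R$. The inequalities correspond to elementary labelings: $(C,\circ)$ to \eqref{eq:corr}, and $(C,\pm)$ to \eqref{eq:disc}. Let $\mu$ be a distribution on these, and put
\[
p_v=\sum_{C\ni v}\mu(C,\circ),\qquad t_v=\sum_{C\ni v}\big(\mu(C,+)+\mu(C,-)\big),\qquad u_v=\sum_{C\ni v}\big(\mu(C,+)-\mu(C,-)\big)a_{C,v}.
\]
In the $\mu$-average of the inequalities, take $y^R_v$ to be the sign of $p_vg_v-u_v$. By the minimax theorem, it suffices to prove
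\[
\sum_v\big(|p_vg_v-u_v|+t_v/\Lambda\big)+B^*\ge\xi\sum_vp_v\big(s_v-\tfrac14\big).
\]
Call $v$ \emph{predictable} if $t_v<\Lambda p_v$ and $|p_vg_v-u_v|<\xi p_v$. Every other variable contributes at least $\xi p_v$ to the left-hand side. So it is enough to show that
\begin{equation}\label{eq:pred}
\sum_{v\text{ predictable}}s_vp_v\le\frac14\sum_vp_v+B^* .
\end{equation}

Apply Lemma~\ref{lem:sample} to $\mu$, for which $b=2$. Let $v$ be predictable, let $m$ be the power of two with $T\le mp_v<2T$, and suppose that $v\notin H_m$. When computed from $\mathcal M_v$, the quantities $\alpha_v$ and $\beta_v$ have means $mp_v$ and $mu_v$, and variances at most $2T$ and $2T\Lambda$. By Chebyshev's inequality, both are within $\xi T/2$ of their means except with probability at most $16\Lambda/(\xi^2T)\le16/\Lambda$. When they are, $\alpha_v\ge mp_v/2\ge T/2$ and
\[
|\alpha_vg_v-\beta_v|\le\xi mp_v+\xi T\le4\xi\alpha_v .
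\]
Together with (S2), this gives $\PP[g_v\in E_v(\Phi_m)]\ge1/2$. By (U2) and \eqref{eq:density}, the left-hand side of \eqref{eq:pred} is therefore at most
\[
\sum_m\frac{2T}{m}\Big(|H_m|+18K\xi\sum_v\PP[\alpha_v\ge T/2]+2B\,\E|\Phi_m|\Big),
\]
where $\alpha_v$ is now computed from $\dec_v(\Phi_m)$.

By (S1), $\E[\alpha_v(\alpha_v-1)]\le(mp_v)^2$, so $\PP[\alpha_v\ge T/2]\le\min\{1,(3mp_v/T)^2\}$. Using \eqref{eq:dyadic} and (S3), the last display is at most
\[
432K\xi\sum_vp_v+O(TB\Lambda^2).
\]
Since $432K\xi<1/4$, this proves \eqref{eq:pred}.
\end{proof}

\subsection{Analysis of the algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:vector}]
The algorithm uses $j+2$ exchanges, and $y\in[-1,1]^V$ by (R2). Since $B^*=\Lambda^{O(1)}$, condition \eqref{eq:cond} gives $2\sqrt kB^*\le k/(4\Lambda)$. Multiply \eqref{eq:corr} and \eqref{eq:disc} by $w_R$ and sum over the regions meeting $C$. By (R2), (R3), and (U1),
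\[
\sum_{v\in C}|y_v|\ge\sum_{v\in C}g_vy_v\ge\frac{\xi|C|}{2}-\frac{k}{4\Lambda},\qquad\Big|\sum_{v\in C}a_{C,v}y_v\Big|\le\frac{|C|}{\Lambda}+\frac{k}{4\Lambda}.
\]
The theorem follows because $k\le|C|$ and $1/\Lambda\le\xi$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cnf} and~\ref{thm:weak}]
Let $a_{C,v}=\pm1$ be the sign of the literal of $v$ in $C$, and make $v$ true exactly when $y_v>0$. By Theorem~\ref{thm:vector}, the positive terms and the negative terms of $\sum_{v\in C}a_{C,v}y_v$ each have total absolute value at least
\[
(\xi/4-2/\Lambda)|C|/2\ge\xi|C|/10 .
\]
Each term has absolute value at most $1$. Positive terms are true literals and negative terms are false literals, so Theorem~\ref{thm:cnf} follows.

For Theorem~\ref{thm:weak}, shrink every constraint to exactly $\delta$ variables. The result is a $(\delta,\min\{r\delta,n\})$-system, and it satisfies \eqref{eq:cond} for $j=3$ once the constant in Theorem~\ref{thm:weak} is large enough. Apply Theorem~\ref{thm:cnf} with all literals positive.
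\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
For (T1), it suffices to achieve error $4\epsilon|C|$ for $\epsilon<1/4$. Start with $x=0\in[-1,1]^V$. Call $v$ \emph{active} if $|x_v|\le1-\epsilon$. Call $C$ \emph{live} if its set $C'$ of active variables has size at least $\epsilon|C|$.

In each step, every live $C$ simulates two constraints on $C'$, with coefficients $a_{C,v}$ and $x_v$ respectively, rounded to multiples of $1/n$. Apply Theorem~\ref{thm:vector} to this $(\epsilon k,2D)$-system, with $2n$ in place of $n$, and add $\epsilon y_v$ to each active $x_v$. Inactive variables never move again.

In a step where $C$ is live, the Cauchy--Schwarz inequality shows that $\sum_{v\in C}x_v^2$ grows by at least
\[
\epsilon^2\xi^2|C'|/16-6\epsilon|C'|/\Lambda\ge\epsilon^3\xi^2|C|/20 .
\]
Hence no constraint is live after $O(\xi^{-2})$ steps. At the moment when $C$ stops being live, $|\sum_{v\in C}a_{C,v}x_v|\le O(\xi^{-2})|C|/\Lambda\le\epsilon|C|$.

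Let $\chi$ be the sign of the final $x$, with ties broken arbitrarily. Compared with that moment, fewer than $\epsilon|C|$ coordinates in $C$ change by up to $2$, and the others change by at most $\epsilon$. The total error is at most $4\epsilon|C|$. Running this with $j+1$ in place of $j$ makes the number of steps $O(\log^{(j)}n)$.

For (T2), use the test on $[q]$ in which $E_v(\phi)=\{i\}$ if $\phi_v$ is a single label spelling $i$, and $E_v(\phi)=\emptyset$ otherwise. Take the assignment from Proposition~\ref{prop:uniform}. Apply (U2) to the labeling that writes $i$ on $C$, and sum with weights $w_R$ over the regions meeting $C$. This gives
\[
\tfrac34\,\#\{v\in C:\omega_v=i\}\le K|C|/q+2\sqrt k\,B(\Lambda+1),
\]
and the last term is at most $\frac34k^{2/3}$ by \eqref{eq:cond}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rand}]
Shrink every constraint to size $\delta$, and put $D=r\delta$. Following \cite{BGKMU}, each variable becomes red, blue, or uncolored with probabilities $1/4,1/4,1/2$. Then every constraint with fewer than $\delta/4$ uncolored variables uncolors all its variables. Afterwards, every constraint has at least $\delta/4$ uncolored variables.

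A constraint fails to contain both colors with probability at most $2(3/4)^\delta+De^{-\delta/8}\le D^{-10}$. These failures are independent for constraints at pairwise distance at least $4$ in the graph that joins intersecting constraints. We use the counting argument of Beck \cite{Beck}. A connected set of $D^3u$ constraints contains $u$ constraints at pairwise distance at least $4$ which are connected in the fourth power of this graph. There are at most $n(eD^4)^u$ such sets. Taking $u=O(\log n)$, we find that with probability at least $1-1/n$, every component of the remaining instance has at most $N=O(D^4\log n)$ nodes.

Put $n'=O(N^2\log n)$. For large $c$, Theorem~\ref{thm:weak} applies with parameters $n'$, $\lceil\delta/4\rceil$, and $r$. It takes
\[
\tau=O(\log n'/\log\delta)=O(1+\log(r\log n)/\log\delta)
\]
rounds. One step of Linial's reduction \cite{Lin} turns an $n$-coloring of a graph of maximum degree $N$ into an $O(N^2\log n)$-coloring. Applied to the $(2\tau+2)$-th power of the remaining network, it gives new identifiers in $[n']$ that are distinct in every ball of radius $\tau+1$.

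Run the algorithm with these identifiers. Around any constraint, they extend to distinct identifiers on its whole component, so that constraint receives both colors.
\end{proof}

\section{Compressing the lists: Proof of Proposition~\ref{prop:compress}}\label{sec:compress}
\subsection{The test on lists}
Choose $\ell=O_\gamma(\log K)$ so that $A=\gamma\ell$ is a positive integer and $6\ell\,2^{-A/2}\le1/K$. For a labeling $\Phi$, let $F_v(\Phi)$ be the set of elements of $\Omega$ that lie in $E_v(\psi)$ for at least two members $\psi$ of $\dec_v(\Phi)$, counted with multiplicity. Let $E'_v(\Phi)\subseteq\Omega^\ell$ consist of the lists with more than
\[
A/2+6\ell\,\pi(F_v(\Phi))
\]
entries in $F_v(\Phi)$. Then $E'$ is a test. Writing $p=\pi(F_v(\Phi))$ and letting $t$ be the least integer exceeding $A/2+6\ell p$, we have
\begin{equation}\label{eq:rare}
\pi(E'_v(\Phi))\le\binom{\ell}{t}p^t\le\Big(\frac{e\ell p}{t}\Big)^t\le e\ell p\,2^{1-t}\le\frac{\pi(F_v(\Phi))}{K}.
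\end{equation}

Suppose that the lists $(\omega_{v,1},\dots,\omega_{v,\ell})$ and the numbers $s^R_v$ are $(K,B,\theta)$-uniform for $E'$. Let $X_v(\Phi)$ be the number of indices $i$ with $\omega_{v,i}\in F_v(\Phi)$. The quantity $(X_v(\Phi)-A/2)_+$ is at most $\ell$ in any case, and at most $6\ell\,\pi(F_v(\Phi))$ if the list of $v$ is not in $E'_v(\Phi)$. So (U2) and \eqref{eq:rare} give, for every $R$ and $\Phi$,
\begin{equation}\label{eq:excess}
\sum_{v\in R}s^R_v\,(X_v(\Phi)-A/2)_+\le7\ell\sum_{v\in R}\pi(F_v(\Phi))+\ell B|\Phi| .
\end{equation}

\subsection{Removing entries}
\begin{lemma}\label{lem:remove}
There is $B'=O(\ell B\Lambda^2)+1$ such that every region $R$ admits numbers $z_{v,i}\in[0,1]$, with $\sum_iz_{v,i}\le A$ for each $v\in R$, satisfying
\begin{equation}\label{eq:remove}
\sum_{v\in R}s^R_v\sum_{i=1}^{\ell}(1-z_{v,i})\,\one[\omega_{v,i}\in E_v(\phi)]\le900\ell\sum_{v\in R}\pi(E_v(\phi))+B'|\phi|
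\end{equation}
for every labeling $\phi$.
\end{lemma}
\begin{proof}
The left-hand side is at most $n\ell$ and $B'\ge1$, so only finitely many $\phi$ matter. Let $\mu$ be a distribution on them with mean length $b$. By the minimax theorem, it suffices to satisfy the $\mu$-average of \eqref{eq:remove}. Put
\[
f_v(\omega)=\mu\{\phi:\omega\in E_v(\phi)\},
\]
and let $\bar f_v=\E_\mu\,\pi(E_v(\phi))$ be the average of $f_v$ over $\Omega$.

For each $v$, set $z_{v,i}=1$ for the $A$ indices with the largest values of $f_v(\omega_{v,i})$, and $z_{v,i}=0$ for the rest. Let $N_{v,m}$ be the number of indices $i$ with $f_v(\omega_{v,i})\ge8/m$. By \eqref{eq:dyadic}, the averaged left-hand side of \eqref{eq:remove} is at most
\begin{equation}\label{eq:layers}
\sum_m\frac8m\sum_{v\in R}s^R_v\,(N_{v,m}-A)_+ .
\end{equation}

Apply Lemma~\ref{lem:sample} to $\mu$. We claim that, for $v\notin H_m$,
\begin{equation}\label{eq:detect}
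(N_{v,m}-A)_+\le4\,\E\,(X_v(\Phi_m)-A/2)_+ .
\end{equation}
We may assume $N_{v,m}>A$. Since $f_v\le\mu(\phi_v\ne\emptyset)$, property (S2) applies. Consider an entry counted by $N_{v,m}$. The number of samples $\phi^i$ for which $E_v(\phi^i)$ contains it is binomial with mean at least $8$. By Chebyshev's inequality, this number is below $2$ with probability at most $8/49$. Hence the entry lies in $F_v(\Phi_m)$ with probability at least $1-8/49-0.01\ge3/4$. By Markov's inequality, $X_v(\Phi_m)\ge N_{v,m}/2$ with probability at least $1/2$, which proves \eqref{eq:detect}.

By \eqref{eq:detect} and \eqref{eq:excess}, the sum \eqref{eq:layers} is at most
\[
\sum_m\frac8m\Big(\ell|H_m|+28\ell\sum_{v\in R}\E\,\pi(F_v(\Phi_m))+4\ell B\,\E|\Phi_m|\Big).
\]
By (S1) and a union bound over pairs of samples, $\PP[\omega\in F_v(\Phi_m)]\le\min\{1,(mf_v(\omega))^2\}$ for each $\omega\in\Omega$. So by \eqref{eq:dyadic}, the middle terms contribute at most $896\ell\sum_{v\in R}\bar f_v$. By (S3), the first terms contribute at most $8\ell b/\log^2n\le b$, and the last terms contribute $O(\ell B\Lambda^2b)$. The total is at most $900\ell\sum_{v\in R}\bar f_v+B'b$, as required.
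\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compress}]
Labels on constraints that miss $R$ only increase the right-hand side of \eqref{eq:remove}. So the leader of $R$ can compute numbers $z^R_{v,i}$ as in Lemma~\ref{lem:remove} from the data of its region, and send them to its members.

By (R2), $\sum_i\sum_{R\ni v}w_Rz^R_{v,i}\le\gamma\ell$. Each variable $v$ can therefore choose an index $i$ with $\sum_{R\ni v}w_Rz^R_{v,i}\le\gamma$. It takes the value $\omega_{v,i}$ and replaces each $s^R_v$ by $s^R_v(1-z^R_{v,i})\ge s^R_v-z^R_{v,i}$. Then (U1) holds with $\theta+\gamma$. Keeping only the chosen index of each variable in \eqref{eq:remove} gives (U2).
\end{proof}

\section{Encoding the samples: Proof of Lemma~\ref{lem:sample}}\label{sec:sample}
\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $h(C)$ be the $\mu$-probability that $C$ is labeled, so that $\sum_Ch(C)\le b$. Let $d$ be the distance in the graph that joins intersecting constraints, and define
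\[
\hat h(C)=\max_{C'}h(C')\,(2D)^{-d(C,C')} .
\]
Then $\hat h\ge h$, and the values of $\hat h$ on intersecting constraints differ by a factor of at most $2D$. At most $D^i$ constraints are at distance $i$ from a given one, so $\sum_C\hat h(C)\le2b$.

\medskip
\noindent\textbf{The encoding.} Put $W=(D\lceil\log n\rceil)^4$. Give each of the $m$ samples an independent uniform \emph{tag} in $[W^4]$. The label of $C$ in $\Phi_m$ depends on which of four ranges contains $m\hat h(C)$.
\begin{itemize}
\item \emph{High:} $m\hat h(C)>W$. The label is a special symbol $\bot$.
\item \emph{Middle:} $W^{-1}\le m\hat h(C)\le W$. If no sample labels $C$, then $C$ has no label. Otherwise, its label lists the pairs $(\text{tag of }\phi^i,\ \phi^i(C))$ over the samples that label $C$. This list is replaced by $\bot$ if two samples with the same tag both label constraints meeting $C$.
\item \emph{Buffer:} $W^{-2}\le m\hat h(C)<W^{-1}$. The label is $\bot$ if some sample labels $C$, and otherwise there is no label.
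\item \emph{Low:} $m\hat h(C)<W^{-2}$. There is no label.
\end{itemize}
A variable that sees $\bot$, or anything malformed, decodes the empty multiset. Otherwise it groups the pairs that it sees by tag, and each group gives one labeling of its constraints. Let $H_m$ be the union of the high constraints.

\medskip
\noindent\textbf{Property (S1).} Suppose that $v$ sees some label and does not see $\bot$. Then $v$ lies in a middle constraint $C$ that carries a list, and every constraint containing $v$ meets $C$. None of these constraints is low, since $2D\le W$. None is high, and those in the buffer are labeled by no sample. Thus $v$ sees all the labels that the samples place on its constraints. The samples concerned have distinct tags, since the list on $C$ was not replaced. Hence $\dec_v(\Phi_m)=\mathcal M_v$.

\medskip
\noindent\textbf{Property (S2).} Some constraint containing $v$ has $mh\ge1/D$, so all of them have $m\hat h\ge1/(2D^2)\ge W^{-1}$. As $v\notin H_m$, they are all middle constraints. Let $\mathcal N$ be the set of constraints that meet one of them. Decoding can fail only if two samples that label members of $\mathcal N$ have the same tag. We have $|\mathcal N|\le D^2$, and each member of $\mathcal N$ has $mh\le2DW$. So the expected number of such pairs is at most $(2D^3W)^2/W^4\le0.01$.

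\medskip
\noindent\textbf{Property (S3).} For each $C$, the sum of $1/m$ over the scales at which $C$ is high is at most $2\hat h(C)/W$. Therefore
\[
\sum_m\frac{|H_m|}{m}\le\frac{4Db}{W}\le\frac{b}{\log^2n},
\]
and the labels on high constraints contribute $O(b/W)$ to $\sum_m\E|\Phi_m|/m$.

When $C$ is a middle or buffer constraint, its label has length $O(\log W)\sum_i|\phi^i(C)|$. The expectation of this is $O(\Lambda m)\,\E_\mu|\phi(C)|$. Each $C$ is in one of these two ranges for only $O(\log W)=O(\Lambda)$ values of $m$. Summing over $m$ and $C$ gives $\sum_m\E|\Phi_m|/m=O(\Lambda^2b)$.
\end{proof}

\end{document}
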